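# Gradient Hölder regularity for the fractional $p$-Laplacian and $g$-Laplacian in the full range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fractional $p$-harmonic functions are locally $C^{1,\alpha}$ for every $0<s<1$ and every $1<p<\infty$. This includes the range $p>2/(1-s)$, where even Lipschitz continuity was expected to fail. The theorem holds for the fractional $g$-Laplacian of Fernández Bonder and Salort, with no restriction linking $s$ to the growth of $g$. The exponent and the constant are uniform as $s\uparrow1$.

## 1. Introduction

Fernández Bonder and Salort [FS] introduced the fractional Orlicz–Sobolev spaces $W^{s,G}$ and the operator
$$(-\Delta_g)^su(x)=\mathrm{p.v.}\int_{\mathbb R^n}g\Big(\frac{u(x)-u(y)}{|x-y|^s}\Big)\frac{dy}{|x-y|^{n+s}},\qquad g=G'.$$
For $g(t)=|t|^{p-2}t$ this is the fractional $p$-Laplacian. They showed that the limit $s\uparrow1$ is governed by
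$$\Delta_{\tilde g}u=\operatorname{div}\Big(\tilde g(|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big),\qquad \tilde g(a)=\int_0^1\!\int_{S^{n-1}}g(at|\omega_1|)\,|\omega_1|\,d\omega\,dt .$$
Solutions of the limit equation are $C^{1,\alpha}$ by Lieberman's theorem [L]. Whether the same holds for $s<1$ is a well-known problem, already for powers; see [GJS] for its history.

### Previous results

For $(-\Delta_p)^su=0$, Hölder continuity is due to Di Castro, Kuusi and Palatucci [DKP]. For $p>2$ the exponent was improved in [BLS], and then to any number below $\min\{1,sp/(p-2)\}$ in [BDLMS]. Lipschitz continuity for $p<2/(1-s)$ is due to Biswas and Topp [BT] and Biswas and Sen [BS]. To our knowledge, $C^{1,\alpha}$ regularity was known in two ranges.

* Giovagnoli, Jesus and Silvestre [GJS] proved it for $2\le p<2/(1-s)$, with constants that do not stay bounded as $s\uparrow1$. They remark that solutions are not expected to be Lipschitz for $p>2/(1-s)$.
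* Zhang [Z] proved it for globally bounded solutions when $1<p<2$ and $sp>p-1$.

For general $g$, the known results give Hölder continuity of $u$ itself [FSV, CKW, BKO].

### Results

Fix $1<p_0<2\le q$ and $\Lambda\ge1$, and put $N=\lceil q\rceil+1$. Let $\mathcal G$ be the class of odd functions $g$ that are positive and of class $W^{N,\infty}_{\rm loc}$ on $(0,\infty)$, and satisfy there
$$(p_0-1)g(t)\le tg'(t)\le(q-1)g(t),\qquad t^j|g^{(j)}(t)|\le\Lambda g(t)\quad(2\le j\le N).$$
For suitable parameters this covers $G(t)=t^p$, $t^{p_1}+t^{p_2}$ and $t^p\log(1+t)$, with any exponents greater than $1$. Put
$$H(t,z)=(1-s)\,g(t/|z|^s)\,|z|^{-n-s}.$$
A *solution* of
$$(1-s)(-\Delta_g)^su=f\quad\text{in }\Omega\tag{1.1}$$
is a measurable function $u$ on $\mathbb R^n$ such that $u\in W^{s,G}_{\rm loc}(\Omega)\cap C(\Omega)$, the tail $\int g(|u|/(1+|y|)^s)(1+|y|)^{-n-s}dy$ is finite, and
$$\tfrac12\iint H(u(y)-u(x),y-x)\,(\phi(y)-\phi(x))\,dx\,dy=\int f\phi\qquad\text{for all }\phi\in C_c^\infty(\Omega).$$
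For $f=0$, the continuity of weak solutions is provided by the Hölder theory cited above.

**Theorem 1.1.** *Let $0<s_0<1$. There are $\alpha\in(0,1)$ and $C$, depending only on $n,s_0,p_0,q,\Lambda$, with the following property. Let $s\in[s_0,1)$ and $g\in\mathcal G$, and let $u$ solve (1.1) in $B_2$. If*
$$\|u\|_{L^\infty(B_2)}\le M,\qquad \|f\|_{C^N(B_2)}+\int_{|y|>2}|H(u(y),y)|\,dy\le g(M),$$
*then $\|u\|_{C^{1,\alpha}(B_1)}\le CM$.*

**Corollary 1.2.** *Let $1<p<\infty$ and $s_0\le s<1$. Every weak solution of $(-\Delta_p)^su=0$ in $B_2$ satisfies*
$$\|u\|_{C^{1,\alpha}(B_1)}\le C\Big[\|u\|_{L^\infty(B_2)}+\Big((1-s)\int_{|y|>2}\frac{|u|^{p-1}}{|y|^{n+sp}}dy\Big)^{\frac1{p-1}}\Big],$$
*where $\alpha>0$ and $C$ depend only on $n,p,s_0$.*

**Corollary 1.3.** *Let $g\in\mathcal G$ and $f\in C^N(\Omega)$. Let $u_s$ be solutions of (1.1) that are uniformly bounded on $\mathbb R^n$. As $s\uparrow1$ they are precompact in $C^1_{\rm loc}(\Omega)$, and every limit solves $-\frac12\Delta_{\tilde g}u=f$.*

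For powers, the ranges $p\ge2/(1-s)$ and $1<p<2$, $sp\le p-1$ are new. Also new are the Orlicz case and the uniformity as $s\uparrow1$. The exponent $\alpha$ comes from compactness and is not explicit.

### Method

For $p\ge2/(1-s)$ the linearized operator has no positive order. However, long-range interactions create a zeroth-order damping term. We show that if this damping dominates at some scale, then the solution is almost affine at that scale (Section 6). A solution that stays away from affine functions at all small scales therefore forces the operator to have positive order (Section 8). A two-point maximum principle then produces an affine blow-up, which is a contradiction (Section 3).

The two-point argument combines the Ishii–Lions method [IL], used for the fractional $p$-Laplacian in [BT], with translations of variable length in the spirit of Caffarelli [C]. Separating large from bounded slopes is familiar from [IS], and is also used in [Z].

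## 2. Preliminaries

Constants may depend on $n,s_0,p_0,q,\Lambda$, and $\approx$ means comparable. We normalize $g(1)=1$. The normalized members of $\mathcal G$ form a compact set in $C_{\rm loc}(\mathbb R)\cap C^2_{\rm loc}(\mathbb R\setminus\{0\})$.

The ratio $g(bt)/g(t)$ lies between $b^{p_0-1}$ and $b^{q-1}$. With $K=\partial_tH$ we have
$$K\approx |H|/|t|,\qquad|\partial_t^i\nabla_z^jH|\le C|H|\,|t|^{-i}|z|^{-j}\quad(i+j\le N).\tag{2.1}$$
Distinguishing whether or not $|b|\le|a|/2$, one obtains
$$|g(a+b)-g(a)|\le C\,\frac{|b|}A\,g(A)\Big(\frac{|a|}A\Big)^{p_0-2}\qquad\text{for }|a|,|b|\le A.\tag{2.2}$$
Note that $|\omega_1|^{p_0-2}$ is integrable on $S^{n-1}$.

Fix a smooth, radial, nonincreasing $\chi$ with $\chi=1$ on $B_1$ and $\chi=0$ off $B_2$. Put $\chi_r(z)=\chi(z/2r)-\chi(z/r)$. Sums over radii are always dyadic. Define
$$I_Ru(x)=\mathrm{p.v.}\!\int H(u(x+z)-u(x),z)\,\chi(z/R)\,dz,\qquad I=I_\infty,$$
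$$F_r(x,t)=\int H(u(y)-t,y-x)\,\chi_r(y-x)\,dy,\qquad F^R(x,t)=f(x)+\sum_{r\ge R}F_r(x,t).$$
Then (1.1) reads $I_Ru+F^R(x,u)=0$, and $F^R$ is nonincreasing in $t$. We also put
$$\mathfrak a(r)=g(r^{1-s})\,r^{-1-s},\qquad E_u(r)=\min_{\zeta\in\mathbb R^n}\frac1r\sup_{B_r}|u-u(0)-\zeta\cdot x|.$$

**Scaling.** Let $\hat u(x)=(u(x_0+rx)-c)/m$ and $\hat g(t)=g(mr^{-s}t)/g(mr^{-s})$. Then $\hat g\in\mathcal G$ and
$$\hat I_{R/r}\hat u(x)=\frac{r^s}{g(mr^{-s})}\,I_Ru(x_0+rx).\tag{2.3}$$

**Test functions.** Suppose $|V(z)-P\cdot z|\le B|z|^2$ on $B_\rho$, where $P\ne0$, $\rho\le1$ and $B\rho\le|P|$. By (2.2),
$$\int_{B_\rho}|H(V(z),z)-H(P\cdot z,z)|\,dz\le C\frac{B}{|P|}\,g(|P|)\,\rho^{1-s}.\tag{2.4}$$
The function $H(P\cdot z,z)$ is odd, so it does not contribute to principal values.

Let $p_0'=p_0/(p_0-1)>2$ and $\varphi=A|\cdot-x_0|^{p_0'}$. For $|x-x_0|\le1$ and $\rho\le1$,
$$\Big|\mathrm{p.v.}\!\int_{B_\rho}H(\varphi(x+z)-\varphi(x),z)\,dz\Big|\le Cg(A)\rho^{1-s}.\tag{2.5}$$
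To see this, use (2.4) for $|z|\le c|x-x_0|$, and $g(A|z|^{p_0'-s})\le g(A)|z|$ for the remaining $z$.

A *test function at $x$* is either a $C^2$ function with nonzero gradient at $x$, or a function $c\pm A|\cdot-x_0|^{p_0'}$. If one touches $u$ from above at $x$, then $I_Ru(x)$ exists in $[-\infty,\infty)$, because its integrand is that of the test function minus a nonnegative function. Inequalities *in the viscosity sense* refer to these pointwise values.

The next lemma is standard; compare [KKL].

**Lemma 2.1.** *Let $u$ solve (1.1) with $f$ continuous. Then $Iu(x)+f(x)\ge0$ wherever a test function touches $u$ from above. The reverse inequality holds wherever one touches from below.*

*Proof.* Let $\varphi$ touch strictly from above at $x$, and suppose $Iu(x)+f(x)<0$. Let $w$ equal $\varphi-\delta$ in $B_\rho(x)$ and $u$ elsewhere. If $\rho$ is small and $\delta=0$, then $Iw(x)+f(x)<0$. By (2.4) and (2.5), the principal values converge uniformly near $x$. Hence $Iw+f<0$ in a fixed smaller ball $B_r(x)$ for all small $\delta$.

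For small $\delta>0$, the function $\phi=(u-w)_+$ is nonzero and compactly supported in $B_r(x)$. By mollification it is admissible in the weak formulation. Monotonicity of $H$ gives $-\int\phi\,Iw\le\int f\phi$, a contradiction. ∎

**Lemma 2.2.** *Let $s\le s_1<1$. Suppose $|u|\le\Gamma$ in $B_4$, $u$ is continuous in $B_1$, and $|I_1u|\le\Gamma$ in $B_1$ in the viscosity sense. Then $\operatorname{osc}_{B_r}u\le Cr^\gamma$ for $r\le1$, with $\gamma=\gamma(s_1)>0$ and $C=C(s_1,\Gamma)$.*

*Proof.* We follow Silvestre [S]. We construct nested intervals of length $A4^{-j\gamma}$ containing $u(B_{4^{-j}})$. For $j=-1,0,1$ this is possible if $A$ is large.

At step $j\ge1$, rescale the ball to $B_1$ and the interval to $[0,1]$. The resulting function $w$ satisfies $|I_{4^j}w|\le\Gamma/g(A)$. Also $1-|4x|^\gamma\le w\le|4x|^\gamma$ for $1\le|x|<4^{j+1}$. Replacing $w$ by $1-w$ if necessary, assume $w\le\frac12$ on at least half of $B_1$.

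Suppose $w(x_1)>1-\vartheta$ for some $x_1\in B_{1/4}$. Then $w-\vartheta|4(x-x_1)|^{p_0'}$ has its maximum over $B_1$ at some $x_2\in B_{1/2}$, and $w(x_2)>1-\vartheta$. By (2.5) and the measure assumption, $B_1$ contributes at most $Cg(\vartheta)-c$ to $I_{4^j}w(x_2)$. The exterior contributes at most
$$\int_{|y|>1}H(|4y|^\gamma-1+\vartheta,\,y-x_2)\,dy,$$
which tends to $0$ uniformly as $\vartheta,\gamma\to0$. For small $\vartheta,\gamma$ and large $A$ this is a contradiction. So $w\le1-\vartheta\le4^{-\gamma}$ in $B_{1/4}$, after decreasing $\gamma$. ∎

## 3. A two-point maximum principle

In this section $s<1$ is fixed, and constants may depend on it.

We say that $u$ satisfies $V(R,\Gamma)$ in an open set if
$$I_Ru(y)-I_Ru(x)\le\Gamma|x-y|$$
whenever $x,y$ lie in the set, $u(x)>u(y)$, and $C^2$ functions with nonzero gradients touch $u$ from above at $x$ and from below at $y$. By Lemma 2.1, a solution satisfies $V(R,\Gamma)$ if $F^R$ is $\Gamma$-Lipschitz in $x$.

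This property is preserved when continuous functions $u_k$ converge locally uniformly to $u$, with $g_k\to g$ and $s_k\to s$. Indeed, make the contacts strict and let $x_k\to x$ be contact points for $u_k$. Using (2.4) on $B_\rho$ and letting $\rho\to0$ gives $\limsup I_Ru_k(x_k)\le I_Ru(x)$. The argument at $y$ is symmetric.

**Lemma 3.1.** *Given $\Lambda_1\ge1$, there are $\iota_0,c,C>0$ with the following property. Let $u$ be bounded on $B_{4R}(x)$. Let $d=|x-y|\in(0,R/4]$, $e=(x-y)/d$ and $m=u(x)-u(y)>0$. Assume:*

1. *$D\ge0$ is $\iota$-Lipschitz on $\mathbb R^n$ with $\iota\le\iota_0$, $D(x)=d$, and $D$ is $C^2$ on $B_d(x)$ with $d|\nabla^2D|\le\iota$.*
2. *$\Phi$ is nondecreasing on $[0,2]$ and $\Phi(1)=1$. On $[\frac12,2]$ it is $C^2$, with $\Lambda_1^{-1}\le\Phi'\le\Lambda_1$ and $0\le\varsigma\le-\Phi''\le\Lambda_1$.*
3. *$u(a)-u(b)\le m\,\Phi(|a-b|/D(a))$ whenever $a\in B_{3R}(x)$ and $0<|a-b|\le2D(a)$.*

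*Put $Ta=a-D(a)e$, $h=d^{-s}g(md^{-s})$ and*
$$U(z)=u(x+z)-u(x),\qquad\sigma(z)=u(T(x+z))-u(x+z)+m\ge0,$$
$$\iota(z)=|\nabla D(x+z)|+|D(x+z)-d|/|z|,\qquad\Sigma=\int_{B_{R/2}}[H(U+\sigma,z)-H(U,z)]\,dz.$$
*Then $u$ is touched at $x$ and $y$ as in the definition of $V$, and*
$$I_Ru(y)-I_Ru(x)\ge(c\varsigma-C\iota)h+c\Sigma-C\int_{d<|z|<3R}\iota(z)\,|H(U,z)|\,dz.\tag{3.1}$$

*Proof.* By scaling, assume $d=m=h=1$. The map $Sz=T(x+z)-y=z-(D(x+z)-1)e$ is bi-Lipschitz, and $u(y+Sz)-u(y)=U+\sigma$. For small $z$, assumption 3 gives
$$U(z)\le\Phi\Big(\frac{|e+z|}{D(x+z)}\Big)-1,\qquad U(z)+\sigma(z)\ge1-\Phi(|e-Sz|).$$
These inequalities give the contacts. Both right-hand sides have the same gradient $P=\Phi'(1)(e-\nabla D(x))$ at $0$.

Fix a small $r_0$. For $|z|<r_0$, let $M(z)$ be the point of $[U,U+\sigma]$ nearest to $P\cdot z$. Then $|M-P\cdot z|\le C|z|^2$. For $|z|\ge r_0$, put $M=U$.

*Comparison of the integrals.* Let $H_1(t,z)=H(t,z)\chi(z/R)$ and $H_2(t,z)=H_1(t,Sz)\det\nabla S(z)$. With $S_0=\nabla S(0)$, we have on $B_{r_0}$
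$$H_2(P\cdot z,z)=H(P\cdot z,S_0z)\det S_0+O(\iota|z|^{1-n-s}).\tag{3.2}$$
The first term on the right is odd. The set $\{|Sz|>\rho\}$ differs from the symmetric set $\{|S_0z|>\rho\}$ by measure $O(\rho^{n+1})$, and there the odd term is $O(\rho^{-n-s})$. By (2.4), $H_2(U+\sigma,z)$ is the sum of this odd term, an integrable function and a nonnegative function. So we may change variables in the principal value:
$$\begin{aligned}I_Ru(y)-I_Ru(x)={}&\int[H_2(U+\sigma,z)-H_2(M,z)]+\int[H_1(M,z)-H_1(U,z)]\\&+\mathrm{p.v.}\!\int(H_2-H_1)(M,z).\end{aligned}$$
The first two integrands are nonnegative, and $\partial_tH_1\approx\partial_tH_2\approx K$ on $B_{R/2}$. So the first two integrals add up to at least $c\Sigma$.

By (2.1), $|H_2-H_1|\le C\iota(z)|H|$ and $|\partial_t(H_2-H_1)|\le C\iota K$. Together with (2.4) and (3.2), this bounds the last integral over $B_{r_0}$ by $C\iota$. The region $r_0\le|z|\le1$ also contributes $O(\iota)$, because $|U|\le\Phi(2)$ there. The remaining region gives the last term of (3.1).

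*The gain from concavity.* It remains to prove $\Sigma\ge c\varsigma$ when $\varsigma\ge C'\iota$ with $C'$ large. Otherwise $c\varsigma$ is absorbed by $C\iota$.

For $|z|<r_0$, put $t=2z\cdot e$, $z^*=z-te$, $D_1=D(x+z)$ and $D_2=D(x+z^*)$. Apply assumption 3 to the pairs $(x+z,T(x+z^*))$ and $(x+z^*,T(x+z))$. This gives
$$\sigma(z)+\sigma(z^*)\ge2\Phi(1)-\Phi(t_1)-\Phi(t_2),\qquad t_1=\frac{D_2+t}{D_1},\quad t_2=\frac{D_1-t}{D_2}.$$
Here $|t_1-1|\ge|t|/2$, and
$$t_1+t_2-2=\frac{(D_1-D_2)^2+t(D_2-D_1)}{D_1D_2}=O(\iota t^2).$$
Hence $\sigma(z)+\sigma(z^*)\ge c\varsigma t^2$. So $\sigma\ge c\varsigma|z|^2$ on at least half of the set $\{r_0/2<|z|<r_0,\ |z\cdot e|\ge|z|/2\}$. At those points, $[U,U+\sigma]$ contains an interval of length $c\varsigma|z|^2$ lying within $C|z|^2$ of $P\cdot z$. On that interval $K\ge c$. Thus $\Sigma\ge c\varsigma$. ∎

The next lemma needs no relation between $s$ and $g$.

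**Lemma 3.2.** *Let $u$ be bounded in $B_4$ and Hölder continuous in $B_1$, and let it satisfy $V(1,\Gamma)$ in $B_1$. Then $u$ is Lipschitz near $0$.*

*Proof.* We may assume $u(x_1)\ne u(0)$ for some $x_1\in B_{1/2}$. Fix $R<|x_1|/10$ and write $I_1u=I_Ru+F(x,u)$. The function $F$ is Lipschitz in $x$. Near $(0,u(0))$ it decreases in $t$ at a rate at least $\lambda_0>0$, because of the contribution of a neighbourhood of $x_1$. So, for a small $\rho<R/4$, pairs $x,y\in B_{2\rho}$ as in the definition of $V$ satisfy
$$I_Ru(y)-I_Ru(x)\le\Gamma'|x-y|-\lambda_0(u(x)-u(y)).\tag{3.3}$$

Let $u\in C^{2\gamma}(B_1)$ with $\gamma<\frac12$. For $\vartheta\in(0,1)$ and a small $\ell$, put
$$\omega(t)=\frac t{1+t}+\vartheta t^\gamma,\qquad\eta(a)=\frac{\ell(\rho^2-|a|^2)_+}{2\rho},\qquad L=\sup_{0<|a-b|\le\eta(a)}\frac{u(a)-u(b)}{\omega(|a-b|/\eta(a))}.$$
It suffices to bound $L$ independently of $\vartheta$. Suppose $L$ is large.

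The quotient tends to $0$ uniformly as $|a-b|\to0$, so the supremum is attained at a pair $(x,y)$. Put $\delta=d/\eta(x)$. Then $m=L\omega(\delta)\ge L\delta/2$, so $\delta$ is small. Lemma 3.1 applies with
$$D=\delta\eta,\qquad\Phi(t)=\omega(\delta t)/\omega(\delta),\qquad\iota=\ell\delta,\qquad\varsigma=c\delta.$$
We claim that
$$\delta\int_{\{|z|<R/4,\ |U|\ge32m\}}|H(U,z)|\,dz\le C\Sigma,\tag{3.4}$$
with $C$ independent of small $\ell$, of $\vartheta$, and of large $L$.

Split the domain into the sets $Z_k=\{|z|<R/4:\ 16km\le|U|<32km\}$, for $k=2,4,8,\dots$. If $Z_k\neq\emptyset$, then $k\delta\le\operatorname{osc}_{B_4}u/L$ is small. Let $z\in Z_k$, $a=x+z$ and $z_j=T^ja-x$. For $j\le k$,
$$|z_j-z|\le k\delta(1+2\ell k\delta)\,\eta(a).$$
A direct computation gives $\omega(k\delta)\le(1-ck\delta)\,k\omega(\delta)$. Telescoping, we obtain for small $\ell$
$$\frac1k\sum_{j<k}\sigma(z_j)=m-\frac{u(a)-u(T^ka)}k\ge m-\frac Lk(1+2\ell k\delta)\,\omega(k\delta)\ge c\,k\delta m.\tag{3.5}$$

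Each application of $T$ changes $u$ by at most $L\omega(2\delta)\le2m$. Hence $14km\le|U(z_j)|\le34km$ and $\sigma(z_j)\le3m$. Moreover $|z_j-z|\le|z|/2$. Indeed, otherwise $|z|<4k\delta\eta(a)$, which would give $|U(z)|\le L\omega(8k\delta)\le8km$.

It follows that $K(t,z_j)\approx|H(U(z),z)|/(km)$ for $t$ between $U(z_j)$ and $(U+\sigma)(z_j)$. So (3.5) yields
$$\delta|H(U(z),z)|\le\frac Ck\sum_{j<k}\big[H((U+\sigma)(z_j),z_j)-H(U(z_j),z_j)\big].$$
The maps $z\mapsto z_j$ are $2$-bi-Lipschitz. They send $Z_k$ into $\{|z|<R/2,\ 14km\le|U|\le34km\}$, and these sets have bounded overlap. Integrating and summing over $k$ proves (3.4).

The integral of $|H(U,z)|$ over $\{|z|>d,\ |U|<32m\}$ is at most $Ch$. Its integral over $R/4\le|z|<3R$ is bounded independently of $\vartheta$. Fix $\ell$ so small that the positive terms in (3.1) absorb the losses $C\ell\delta h$ and $C\ell\Sigma$. Then (3.3) gives $\lambda_0m\le\Gamma'd+C\delta\le C\delta$. Since $m\ge L\delta/2$, this bounds $L$. ∎

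**Lemma 3.3.** *Let $u$ be as in Lemma 3.2. Suppose that, for some $\gamma\in(0,\frac12)$,*
$$\mathfrak a(r)\le C(\rho/r)^{2\gamma}\,\mathfrak a(\rho)\qquad(0<\rho\le r\le1).\tag{3.6}$$
*Then $\liminf_{\rho\to0}E_u(\rho)=0$.*

*Proof.* Assume $u(0)=0$. Put $L=\lim_{r\to0}\operatorname{Lip}(u,B_r)$ and $u_\rho(x)=u(\rho x)/\rho$. Along a sequence of dyadic $\rho\to0$, the rescaled nonlinearities converge, and $u_\rho$ converges to an $L$-Lipschitz function $w$ on $\mathbb R^n$. It suffices to show that $w$ is affine. Suppose it is not. Then $L>0$.

For $|x|\le r\le\frac12$ and $|t|\le Cr$ we have $|\nabla_xF_r(x,t)|\le C\mathfrak a(r)$. By (3.6),
$$\Gamma+\sum_{R\rho\le r\le1}\mathfrak a(r)\le CR^{-2\gamma}\mathfrak a(\rho).$$
Hence, for each dyadic $R\ge4$ and all small $\rho$, the function $u_\rho$ satisfies $V(R,CR^{-2\gamma})$ in $B_R$. So does $w$.

*Step 1: $w(a)-w(b)<L|a-b|$ whenever $a\ne b$.* (A similar criterion appears in [Z].) If equality holds, cones touch $w$ from above at $a$ and from below at $b$. The integrand of $I_Rw(b)-I_Rw(a)$ is nonnegative. Letting $R\to\infty$ shows that it vanishes. Thus $w(z+a-b)-w(z)=L|a-b|$ for all $z$. Consequently
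$$w(z)-w(z')\le L|z-z'+j(a-b)|-jL|a-b|\ \longrightarrow\ L(z-z')\cdot\frac{a-b}{|a-b|}\qquad(j\to\infty).$$
So $w$ is affine, contrary to assumption.

*Step 2.* Fix a small $t_0$ with $t_0^\gamma\le\frac18$. By Step 1, there is $\epsilon\in(0,\frac12)$ such that
$$w(a)-w(b)\le L(1-2\epsilon)|a-b|\qquad\text{for }|a|\le2,\quad t_0/4\le|a-b|\le t_0.$$
Put $\eta=1+\epsilon\chi$ and $\omega(t)=L(1+\frac\epsilon2)(t-\epsilon t^{1+\gamma})$. For $R$ large and then $\rho$ small, let
$$\mu=\max\{u_\rho(a)-u_\rho(b)-\omega(|a-b|/\eta(a)):\ |a|\le4R,\ |a-b|\le t_0\}.$$
We have $\mu>0$, because $\operatorname{Lip}(u_\rho,B_{t_0/2})\ge L>\omega'(0)/(1+\epsilon)$.

For $|a|\ge2$ the expression is nonpositive, since $\omega(t)\ge L(1+\frac\epsilon4)t$ on $[0,t_0]$. For $|a|\le2$ and $|a-b|\ge t_0/4$ it is negative, by the choice of $\epsilon$. So the maximum is attained at a pair $(x,y)$ with $|x|<2$ and $0<d<t_0/4$. At this pair $m\approx d$.

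Put $\delta=d/\eta(x)$. Apply Lemma 3.1 with $D=\delta\eta$ and $\Phi(t)=(\mu+\omega(\delta t))/m$. Writing $\hat{\mathfrak a}(r)=\mathfrak a(\rho r)/\mathfrak a(\rho)$, we have
$$\varsigma\approx\epsilon d^\gamma,\qquad\iota\le C\epsilon d,\qquad\iota(z)\le C\epsilon d\min\{1,|z|^{-1}\},\qquad h\approx d\,\hat{\mathfrak a}(d).$$
By (3.6), the last term of (3.1) is at most
$$C\epsilon d\sum_{d/2\le r\le4R}\min\{r,1\}\,\hat{\mathfrak a}(r)\le C\epsilon d^{1+2\gamma}\,\hat{\mathfrak a}(d).$$
Therefore
$$\epsilon\,(cd^\gamma-Cd^{2\gamma})\,\hat{\mathfrak a}(d)\le CR^{-2\gamma},$$
with constants independent of $t_0,\epsilon,R,\rho$. Since $\hat{\mathfrak a}(d)\ge cd^{-2\gamma}$, the left side is at least $c\epsilon$ if $t_0$ was chosen small. This is impossible for large $R$. ∎

## 4. Reduction to a compactness statement

We use Lieberman's theorem [L] in the following form. Weak solutions of $\Delta_{\tilde g}v=\text{const}$ are $C^{1,\alpha_0}_{\rm loc}$, for some $\alpha_0=\alpha_0(n,p_0,q)>0$. If the constant is zero, then
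$$[\nabla v]_{C^{\alpha_0}(B_R)}\le CR^{-1-\alpha_0}\sup_{B_{2R}}|v|.\tag{4.1}$$
Fix the exponents
$$\theta=\frac{s_0}2,\quad\nu=\frac{s_0}4,\quad\kappa=\frac{s_0\nu}4,\quad\beta=\min\Big\{\frac\kappa2,\frac{\alpha_0}2,\frac1{2q+2}\Big\},\quad\varpi=q(1-s+\beta)-s.$$

An *admissible sequence* consists of solutions $u_k$ in balls $B_{R_k}$, with $R_k\to\infty$ and data $s_k\in[s_0,1)$, $g_k\in\mathcal G$, $f_k$, together with decompositions
$$u_k=\xi_k\cdot x+\epsilon_k\psi_k,\qquad|\xi_k|+\epsilon_k=1,\qquad\psi_k(0)=0.$$
We require that, for some $C_0$ independent of $k$,
$$|\psi_k|\le C_0(1+|x|)^{1+\beta},\qquad|\nabla^jf_k|\le C_0R_k^{\varpi_k-j}\quad(0\le j\le N)\qquad\text{in }B_{R_k},$$
$$\epsilon_k^{-1}\le C_0R_k^\beta,\qquad\int_{|y|>R_k}|H_k(u_k(y),y)|\,dy\le C_0R_k^{\varpi_k}.$$

**Proposition 4.1.** *Every admissible sequence has a subsequence along which $\psi_k\to\psi$ locally uniformly, where $\psi$ is Lipschitz near $0$ and $\liminf_{\rho\to0}E_\psi(\rho)=0$.*

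*Proof of Theorem 1.1, assuming Proposition 4.1.* Let $x_0\in B_1$ and $v=(u(x_0+\cdot)-u(x_0))/(C_1M)$, with $C_1$ large. After rescaling $g$ and $f$, the function $v$ is a solution in $B_1$ with
$$v(0)=0,\qquad\|v\|_{L^\infty(B_1)}\le1,\qquad\|f\|_{C^N(B_1)}+\int_{|y|>1}|H(v(y),y)|\,dy\le1.$$
By Campanato's characterization of $C^{1,\alpha}$, it suffices to prove $E_v(r)\le Cr^\alpha$ for all such $v$. Put
$$\mathcal E(r)=\max\Big\{r^\beta,\ \sup_{r\le t\le1}(r/t)^\beta E_v(t)\Big\}.$$

*Claim.* There is a uniform $r_0\in(0,\frac12)$ such that, for each $r\le r_0$, some $\rho\in[r_0,1]$ satisfies $\mathcal E(\rho r)\le\frac12\mathcal E(r)$.

Since $\mathcal E(\rho r)\ge\rho^\beta\mathcal E(r)$, such a $\rho$ is at most $2^{-1/\beta}$. Iterating the claim gives $E_v(r)\le Cr^\alpha$ with $\alpha=\log2/\log(1/r_0)$.

Suppose the claim fails. Then there are $v_k$ and $r_k\le1/k$ with $\mathcal E(\rho r_k)>\frac12\mathcal E(r_k)$ for all $\rho\in[1/k,1]$. Let $\zeta(t)$ be an optimal slope for $E_{v_k}(t)$. Put $\mu=|\zeta(r_k)|+\mathcal E(r_k)$ and
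$$u_k(x)=\frac{v_k(r_kx)}{r_k\mu},\qquad\xi_k=\frac{\zeta(r_k)}\mu,\qquad\epsilon_k=\frac{\mathcal E(r_k)}\mu,\qquad R_k=\frac1{r_k}.$$

Summing over dyadic scales gives $|\zeta(Rr_k)-\zeta(r_k)|\le CR^\beta\mathcal E(r_k)$ for $1\le R\le R_k$. Together with $|\zeta(1)|\le2$ and $\mathcal E(r_k)\ge r_k^\beta$, this gives the required bounds on $\psi_k$ and $\epsilon_k$. Since $\mu\ge r_k^\beta$, the factor in (2.3) is at most $R_k^{\varpi_k}$. So the sequence is admissible.

The failure of decay says that
$$\max\Big\{\rho^\beta,\sup_{\rho\le t\le1}(\rho/t)^\beta E_{\psi_k}(t)\Big\}\ge\tfrac12\qquad(1/k\le\rho\le1).$$
The limit $\psi$ satisfies this for every $\rho\in(0,1]$. Since $E_\psi$ is bounded on $(0,1]$, for each small $\rho$ there is $t\in[\rho,C\rho]$ with $E_\psi(t)\ge\frac12$. Since $tE_\psi(t)$ is nondecreasing, $E_\psi(C\rho)\ge1/(2C)$. This contradicts Proposition 4.1. ∎

Corollary 1.2 is a special case of the theorem. For Corollary 1.3, the theorem and scaling give precompactness. In the weak formulation, the region $|x-y|\ge\rho$ contributes $O(1-s)$. In the remaining region, substitute $t=|x-y|^{1-s}$. By $C^1_{\rm loc}$ convergence, the limit is
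$$\tfrac12\int\!\int_0^1\!\int_{S^{n-1}}g(t\nabla u\cdot\omega)\,\nabla\phi\cdot\omega\,d\omega\,dt\,dx=\tfrac12\int\tilde g(|\nabla u|)\frac{\nabla u}{|\nabla u|}\cdot\nabla\phi\,dx.$$

The rest of the paper proves Proposition 4.1. We pass to subsequences freely, and assume that $s_k,g_k,\xi_k,\epsilon_k$ converge. Constants may depend on $C_0$, and we often omit the index $k$.

One estimate is used repeatedly. Let $r\ge1$ and $|\phi|\le Cr^{1+\beta}$. Let $b$ be an even weight, $0\le b\le1$, supported in $r\le|z|\le4r$. Then
$$\epsilon^{-1}\Big|\int H(\xi\cdot z+\epsilon\phi(z),z)\,b(z)\,dz\Big|\le C(1-s)r^{\varpi}.\tag{4.2}$$
This is immediate if $\epsilon\ge\frac12$. Otherwise, subtract the odd function $H(\xi\cdot z,z)$ and use (2.2) with $A=Cr^{1+\beta-s}$. For bounded $\phi$, the same argument bounds the contribution of any fixed annulus by $C(1-s)$.

## 5. The case $s_k\to1$

**Lemma 5.1.** *Let $s_k\to1$, $T_k\to\infty$, and $u_k=\xi_k\cdot x+\epsilon_k\psi_k$ with $|\xi_k|+\epsilon_k=1$. Suppose $\psi_k$ is continuous and $|\psi_k|\le C(1+|x|)^{1+\beta}$ on $B_{3T_k}$. Suppose $\epsilon_k^{-1}I_{T_k}u_k\to0$ locally uniformly in the viscosity sense. Then every locally uniform limit $\psi$ of $\psi_k$ is affine.*

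*Proof.* Assume $(g_k,\xi_k,\epsilon_k)\to(g,\xi,\epsilon)$. Let a smooth $\varphi$ touch $\psi$ strictly from above at $x$, with $P=\xi+\epsilon\nabla\varphi(x)\ne0$. Evaluate the equation at nearby contact points of $\psi_k$.

By (4.2), the region $|z|\ge\rho$ contributes $O(1-s_k)$. In $B_\rho$, replace $\psi_k$ by $\varphi$, subtract the odd term, and substitute $t=|z|^{1-s_k}$. By (2.2), the resulting integrands are uniformly integrable. In the limit,
$$A(P):\nabla^2\varphi(x)\ge0,\qquad A(P)=\int_0^1\!\int_{S^{n-1}}t\,g'(tP\cdot\omega)\,\omega\otimes\omega\,d\omega\,dt.$$
The reverse inequality holds for contacts from below.

If $\epsilon=0$, this is an elliptic equation with constant coefficients. Since $\psi$ grows subquadratically, it is affine.

If $\epsilon>0$, then $u=\xi\cdot x+\epsilon\psi$ solves $\Delta_{\tilde g}u=0$ in the viscosity sense, for test functions with nonzero gradient. We compare it with weak solutions, in the spirit of [JLM]. In a ball $B$, solve $\Delta_{\tilde g}v=-\delta<0$ with smooth boundary data $\ge u$. Then $v\in C(\overline B)\cap C^1(B)$, and $v$ is $C^2$ where $\nabla v\ne0$.

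Suppose $\max(u-v)>0$. For small $e$, the maximum $M(e)=\max_{\overline B}(u(\cdot+e)-v)$ is attained at a point $x_e$ in a fixed compact subset of $B$. The viscosity inequality forces $\nabla v(x_e)=0$. Hence, uniformly,
$$M(e')\ge u(x_e+e)-v(x_e+e-e')\ge M(e)-o(|e-e'|).$$
So $M$ is constant near $0$. This gives $v(x_0-e)\ge v(x_0)$ for small $e$. But $v$ has no local minimum, by comparison with the radial solution on a small ball. Thus $u\le v$.

Argue symmetrically from below, let $\delta\to0$, and let the boundary data tend to $u$. This shows that $u$ is a uniform limit in $B$ of weak solutions of $\Delta_{\tilde g}v=0$. So $u$ satisfies (4.1) for every $R$. Since $\beta<\alpha_0$, it is affine. ∎

Now consider an admissible sequence with $s_k\to1$. Eventually $\varpi_k+\beta\le-\frac14$. By admissibility and (4.2), both $\epsilon_k^{-1}I_{R_k/4}u_k$ and $\epsilon_k^{-1}I_1u_k$ tend to $0$ locally uniformly in the viscosity sense. By Lemma 5.1, it only remains to prove equicontinuity.

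Fix a ball $B$, write $d_x=\operatorname{dist}(x,\partial B)$, and set
$$L_k=\sup_{x\ne y\in B}\min\{d_x,d_y\}^{1/2}\,\frac{|\psi_k(x)-\psi_k(y)|}{|x-y|^{1/2}}.$$
Each $L_k$ is finite for large $k$, because $u_k$ is Lipschitz on $\overline B$ by Lemmas 2.2 and 3.2.

Suppose $L_k\to\infty$, and choose $x_k,y_k$ attaining at least $L_k/2$. Write $d=|x_k-y_k|$, $D=\min\{d_{x_k},d_{y_k}\}$ and $m=|\psi_k(x_k)-\psi_k(y_k)|$. Then $D/d\to\infty$ and $m\ge d$. The functions
$$\hat\psi_k=\big(\psi_k(x_k+d\,\cdot)-\psi_k(x_k)\big)/m$$
have $C^{1/2}$ seminorm at most $3$ on $B_{D/2d}$. They satisfy $|\hat\psi_k|\le C|x|^{1/2}$ on $B_{3/d}$.

Put $\mu=|\xi_k|+\epsilon_km/d\in[1,m/d]$. Then
$$\hat u_k=\frac{u_k(x_k+d\,\cdot)-u_k(x_k)}{d\mu}=\hat\xi_k\cdot x+\hat\epsilon_k\hat\psi_k,\qquad|\hat\xi_k|+\hat\epsilon_k=1,\quad\hat\epsilon_k\ge\epsilon_k.$$
By (2.3), $|\hat\epsilon_k^{-1}\hat I_{1/d}\hat u_k|\le d^{s_k-(q-1)(1-s_k)}\to0$. Lemma 5.1 shows that a limit of $\hat\psi_k$ is affine. But this limit is nonconstant and globally $C^{1/2}$, a contradiction.

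This proves Proposition 4.1 when $s_k\to1$.

## 6. The far field

From now on $s_k\le s_1<1$, and constants may depend on $s_1$. If $\lim\epsilon_k>0$, we absorb the linear part into $\psi_k$. This leaves two cases:

* the *flat case*, $\epsilon_k\to0$;
* the *nonflat case*, $\xi_k=0$, $\epsilon_k=1$, $\psi_k=u_k$.

Define the damping coefficients
$$Y=\{y:|u(y)|\ge|y|^\theta\},\qquad\lambda_r=\int_YK(u(y),y)\chi_r(y)\,dy,\qquad\lambda^R=\sum_{r\ge R}\lambda_r,\qquad\lambda=\lambda^1.$$
They are finite, and $\lambda-\lambda^R\le C(R)$ for large $k$. The next lemma says that the far field is a polynomial plus a damping term, up to an error that is small relative to $1+\lambda$.

**Lemma 6.1.** *Let $X\ge1$. For dyadic $R\ge R(X)$ and all large $k$, there is a polynomial $P^R$ of degree less than $N$ such that*
$$|\epsilon^{-1}F^R(x,\xi\cdot x+\epsilon\tau)-P^R(x)+\lambda^R\tau|\le C_XR^{-\kappa}(1+\lambda)\qquad(|x|,|\tau|\le X).\tag{6.1}$$

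*Proof.* The Taylor remainder of $\epsilon^{-1}f$ is $O(R_k^{\beta+\varpi-N})$, which tends to $0$. It therefore suffices to expand each $\epsilon^{-1}F_r$ as a polynomial minus $\lambda_r\tau$, with error $Cr^{-\kappa}(1+\lambda)$. The polynomials are then summable, because the $F_r$ and the errors are. Below, $y$ ranges over $r/2\le|y|\le5r$.

*Scales with $\epsilon\ge r^{-\nu}$.* Let $|t|\le X$. The points $y\notin Y$ contribute $O(r^{-s})$ to $F_r(x,t)$. For $y\in Y$, (2.1) shows that the integrand equals
$$H(u(y),y-x)\chi_r(y-x)-tK(u(y),y)\chi_r(y)+O(r^{-\theta})K(u(y),y).$$
The first term is its Taylor polynomial in $x$, up to $O(r^{-N})|H(u(y),y)|$. By admissibility, the integral of $|H(u(y),y)|$ over the annulus is at most $Cr^q$. After division by $\epsilon$, the total error is at most
$$Cr^\nu(r^{-s}+r^{-\theta}\lambda+r^{-1})\le Cr^{-\kappa}(1+\lambda).$$

*Scales with $\epsilon<r^{-\nu}$.* Here $|\xi|\ge\frac12$. Also $5r<R_k$, since $\epsilon^{-1}\le C_0R_k^\beta$ and $\beta<\nu$. Put $\mathfrak A(r)=\sup_{1\le r'\le r}\mathfrak a(r')$. We prove that, for an affine function $P_r$,
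$$|\epsilon^{-1}F_r(x,\xi\cdot x+\epsilon\tau)-P_r(x)+\lambda_r\tau|\le Cr^{-\kappa}\mathfrak A(r).\tag{6.2}$$
The proof uses only the growth bound on $\psi$, and not the equation.

Estimate (6.2) is enough. Indeed, for large dyadic $r'\le r$ we have $|u|\approx r'$ on $\{|\xi\cdot y|\ge|y|/4\}\cap\operatorname{supp}\chi_{r'}$. Hence
$$\lambda_{r'}\ge c\,\mathfrak a(r'),\qquad\text{and so}\qquad\mathfrak A(r)\le C(1+\lambda).\tag{6.3}$$

Put $w=r^{1-\nu/2}$ and $w_0=C_X(1+\epsilon r^{1+\beta})$ with $C_X$ large. Then $w_0\ll w$. Define
$$Q=r^n\sup\{K(t,y):\ 1\le t\le2w,\ r/2\le|y|\le5r\}.$$
We have $r^nK(t,y)\approx r^{-2s}g(b)/b$ with $b=tr^{-s}$. If $b\le1$, this is at most $r^{-sp_0}$. If $b\ge1$, write $b=(r')^{1-s}$. Then $r'\le r^{1-\nu/4}$, and the expression equals $\mathfrak a(r')(r'/r)^{2s}$. Therefore
$$Q\le Cr^{-2\kappa}\mathfrak A(r).\tag{6.4}$$

By oddness, $\epsilon^{-1}F_r=\int\Psi(x,\tau;y)\,dy$, where $z=y-x$ and
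$$\Psi=\epsilon^{-1}\big[H(\xi\cdot z+\epsilon(\psi(y)-\tau),z)-H(\xi\cdot z,z)\big]\chi_r(z).$$
Put $v=|\xi\cdot y|$. For $v\ge w_0$, write
$$\Psi=(\psi(y)-\tau)\,\chi_r(z)\int_0^1K(\xi\cdot z+\vartheta\epsilon(\psi(y)-\tau),z)\,d\vartheta.$$
By (2.1),
$$|\nabla_{x,\tau}^j\Psi|\le Cr^{1+\beta}v^{-j}K(v,y)\qquad(j=1,2).\tag{6.5}$$
We distinguish three zones.

*Zone $v\ge w$.* Expand $\Psi$ to first order at $(0,0)$. Here $y\in Y$ and $\partial_\tau\Psi(0,0)=-K(u(y),y)\chi_r(y)$. Since $\int K(v,y)\,dy\le C\mathfrak a(r)$, the integrated remainder is at most $Cr^{\beta+\nu-1}\mathfrak a(r)$. The part of $\lambda_r$ coming from $v<w$ is at most $CQ$.

*Zone $w_0\le v<w$.* Replace $\Psi(x,\tau)$ by $\Psi(0,0)$. By (6.5), the integrated error is at most $CQr^\beta\int_1^wdv/v\le CQr^\beta\log r$.

*Zone $v<w_0$.* Again replace $\Psi(x,\tau)$ by $\Psi(0,0)$. This zone has volume at most $Cr^{n-1}w_0$.

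If $\epsilon r^{1+\beta}\ge1$, estimate the two terms of $\Psi$ separately. Their first arguments have size $O(w_0)$ and vary by $O(1)$. So $|\Psi(x,\tau)-\Psi(0,0)|\le C\epsilon^{-1}Qr^{-n}$, while $w_0\le C\epsilon r^{1+\beta}$.

If $\epsilon r^{1+\beta}<1$, then $w_0\le C$. Now (2.2) with $A=Cr^{-s}$ gives $|\Psi|\le CQr^{1+\beta-n}|\xi\cdot z|^{p_0-2}$.

In both cases the integrated error is at most $CQr^\beta$. Adding the three zones and using (6.4) and $\beta\le\kappa/2$ proves (6.2). ∎

**Lemma 6.2.** *If $\lambda\to\infty$, a subsequence of $\psi_k$ converges locally uniformly to an affine function. If $\lambda$ is bounded, then for each fixed large $R$ the polynomials $P^R$ are bounded in $k$.*

*Proof.* Let $x_0\in B_X$ and $\rho<\frac12$. For $A=A(X,\rho)$ large, $\psi_k-A|\cdot-x_0|^{p_0'}$ has its maximum over $B_1(x_0)$ at some $x\in B_\rho(x_0)$. There $\psi_k(x)\ge\psi_k(x_0)$. In both the flat and nonflat cases, this gives a test function for $u_k$ when $k$ is large.

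By (2.4), (2.5) and (4.2), we have $\epsilon^{-1}I_Ru_k(x)\le C(X,\rho,R)$. Apply Lemma 2.1 and (6.1), with $X$ enlarged to cover the values of $\psi_k$. Arguing symmetrically from below, we obtain
$$\|P^R-\lambda^R\psi_k\|_{L^\infty(B_X)}\le C_X\rho\,\|P^R\|_{L^\infty(B_X)}+C_XR^{-\kappa}\lambda+C(X,\rho,R).$$
Here we used the equivalence of norms on polynomials of degree less than $N$.

Taking $\rho$ small gives $\|P^R\|_{L^\infty(B_X)}\le C_X\lambda+C(X,R)$. This proves the second assertion.

If $\lambda\to\infty$, divide by $\lambda$ and note that $\lambda^R/\lambda\to1$. Let $k\to\infty$, then $\rho\to0$ and $R\to\infty$. The distance in $L^\infty(B_X)$ from $\psi_k$ to the polynomials of degree less than $N$ tends to zero, for every $X$. So a subsequence converges to a polynomial. By the growth bound, it is affine. ∎

It remains to prove Proposition 4.1 when $\lambda$ is bounded.

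## 7. The flat case with bounded damping

Let $J(z)=K(\xi\cdot z,z)$, formed with the limits of $s_k,g_k,\xi_k$. This kernel is even, positive almost everywhere, and locally integrable away from $0$. Moreover $\int_{B_1}|z|^2J<\infty$. Since $\int J\chi_r\le C\mathfrak a(r)$, (6.3) gives
$$\int_{|z|>1}J<\infty,\qquad\sup_r\mathfrak A(r)<\infty.$$
On every fixed annulus, (2.2) gives uniform integrability. Hence, for any uniformly bounded functions $\phi_k$,
$$\epsilon_k^{-1}\big[H_k(\xi_k\cdot z+\epsilon_k\phi_k,z)-H_k(\xi_k\cdot z,z)\big]-J\phi_k\to0\quad\text{in }L^1.\tag{7.1}$$

Suppose functions with $C^2$ norm at most $A$ touch $\psi_k$ from above on $B_\rho(x_k)$, where $x_k\in B_X$. Then (2.4), (6.1) and (7.1) give
$$\begin{aligned}\int_{|z|>\rho}(\psi_k(x_k+z)-\psi_k(x_k))\,J(z)\chi(z/R)\,dz&+P^R(x_k)-\lambda^R\psi_k(x_k)\\&\ge-CA\rho^{1-s_1}-C_XR^{-\kappa}-o(1).\end{aligned}\tag{7.2}$$
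The symmetric inequality holds for contacts from below.

**Equicontinuity.** Suppose $a_k,b_k\to x_0$ and $\psi_k(a_k)-\psi_k(b_k)\ge2\delta>0$. Maximize
$$\psi_k(x)-\psi_k(y)-A|x-y|^2-B|x-x_0|^2$$
over $\overline B_2(x_0)\times\overline B_2(x_0)$, where $B$ is large and fixed and $A\ge B$. For large $k$ the maximum points $x_k,y_k$ lie in $B_1(x_0)$. They satisfy $\psi_k(x_k)-\psi_k(y_k)\ge\delta$ and $|x_k-y_k|\le CA^{-1/2}$.

Subtract the two versions of (7.2). For $\rho<|z|<\rho_1<1$, use maximality under the translation $(x,y)\mapsto(x+z,y+z)$ and the evenness of $J$. With $J_1=J\chi(\cdot/R)\mathbf 1_{\{|z|>\rho_1\}}$, letting $k\to\infty$ and then $\rho\to0$ gives
$$\delta\int J_1\le B\int_{B_{\rho_1}}|z|^2J+C_R\sup_{|e|\le CA^{-1/2}}\big(\|J_1(\cdot+e)-J_1\|_{L^1}+|e|\big)+CR^{-\kappa}.$$
Let $A\to\infty$, then $\rho_1\to0$ and $R\to\infty$. The right side tends to zero, a contradiction. So $\psi_k\to\psi$ locally uniformly along a subsequence.

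**The limit is affine.** Pass to limits of $P^R$ and $\lambda^R$, keeping the notation. Put
$$\mathcal L_R\phi(x)=\mathrm{p.v.}\!\int(\phi(x+z)-\phi(x))\,J(z)\chi(z/R)\,dz-\lambda^R\phi(x).$$
By (7.2), $|\mathcal L_R\psi+P^R|\le C_XR^{-\kappa}$ in $B_X$ in the viscosity sense. This also holds in distributions. Indeed, sup-convolutions of $\psi$ are semiconvex and satisfy the lower bound almost everywhere, up to a vanishing error. Their second differences are bounded below by $-C|z|^2$, so Tonelli's theorem gives the distributional inequality. Inf-convolutions give the upper bound.

Fix $\zeta\ne0$. Choose $\varphi\in C_c^\infty$ with vanishing moments of order less than $N$, and with Fourier transform $\widehat\varphi(\zeta)\ne0$. Then $h_R=\mathcal L_R\varphi$ satisfies $\psi*h_R\to0$ pointwise.

Let $W=(1+|x|)^{1+\beta}$. Apply (6.2) with $\tau=0$ and with $\psi$ replaced by any measurable $\phi$ satisfying $|\phi|\le W$. Let $k\to\infty$, using (7.1), and integrate against $\varphi$. By duality,
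$$\|(J\chi_r)*\varphi\|_{L^1(W)}\le Cr^{-\kappa}.$$
Since $\int_{|z|>1}J<\infty$ and $\lambda^R$ decreases to some $\lambda^\infty\ge0$, the functions $h_R$ converge in $L^1(W)$ to some $h$. Thus $\psi*h=0$, and
$$\widehat h(\zeta)=-\Big(\lambda^\infty+\int(1-\cos\zeta\cdot z)\,J(z)\,dz\Big)\widehat\varphi(\zeta)\ne0.$$

Wiener's local inversion lemma for the Beurling algebra $L^1(W)$ [RS] gives $h'\in L^1(W)$ with $\widehat h\,\widehat{h'}=1$ near $\zeta$. If $\phi$ is a Schwartz function with Fourier support close to $\zeta$, then $\psi*\phi=\psi*h*h'*\phi=0$. Therefore $\widehat\psi$ is supported at the origin. So $\psi$ is a polynomial, and by its growth it is affine.

## 8. The nonflat case with bounded damping

Now $\psi_k=u_k$. By Lemmas 6.1 and 6.2, $F^1(x,t)$ is locally bounded, uniformly in $k$. So is $\nabla_x^NF^1$, since $|\nabla_x^NF_r|\le Cr^{q-N}$ and $\nabla^Nf_k\to0$. By interpolation, $F^1$ is locally Lipschitz in $x$, uniformly in $k$.

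By Lemma 2.2, $u_k$ converges locally uniformly to a locally Hölder function $u$. It satisfies $V(1,\Gamma)$ in $B_1$ for some $\Gamma$. By Lemma 3.2, $u$ is Lipschitz near $0$.

Suppose, for a contradiction, that $E_u(r)\ge c_0>0$ for all small $r$. We claim that the limiting function $\mathfrak a$ satisfies
$$S(\rho):=\sum_{\rho\le r\le1}\mathfrak a(r)\le C\,\mathfrak a(\rho)\qquad\text{for all dyadic }\rho\le1.\tag{8.1}$$

If not, choose a sequence $\rho\to0$ with $S(\rho)/\mathfrak a(\rho)\to\infty$. For each $\rho$, choose $k$ so large that $\|u_k-u\|_{L^\infty(B_1)}\le\rho^2$ and $\mathfrak a_k\approx\mathfrak a$ on $[\rho,1]$. The functions $\hat u(y)=u_k(\rho y)/\rho$ form an admissible sequence, with $\xi=0$, $\epsilon=1$ and radii $R_k/\rho$. This follows from $|u(x)|\le C|x|$ in $B_1$ and from (2.3), whose factor is at most $\rho^{-\varpi_k}$.

For each small $r$ we have $\sup_{B_r}|u|\ge c_0r$. By the Lipschitz bound, there is a ball of radius $cr$ on which $|u(y)|\approx|y|\approx r$. If $r\ge C\rho$, the rescaled ball lies in the set $Y$ associated with $\hat u$. It contributes at least $c\,\mathfrak a(r)/\mathfrak a(\rho)$ to the damping coefficient $\hat\lambda$.

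These balls have bounded overlap. Neighbouring terms of $S(\rho)$ are comparable, so the boundedly many omitted terms do not matter. Thus
$$\hat\lambda\ge cS(\rho)/\mathfrak a(\rho)\to\infty.$$
By Lemma 6.2, $E_{\hat u}(1)\to0$ along a subsequence. This contradicts $E_u(\rho)\ge c_0$, and proves (8.1).

From (8.1) we get $S(2\rho)=S(\rho)-\mathfrak a(\rho)\le(1-1/C)S(\rho)$. Hence, for some $\gamma\in(0,\frac12)$ and all dyadic $\rho\le r\le1$,
$$\mathfrak a(r)\le S(r)\le(\rho/r)^{2\gamma}S(\rho)\le C(\rho/r)^{2\gamma}\mathfrak a(\rho).$$
This gives (3.6). Lemma 3.3 now yields $\liminf_{r\to0}E_u(r)=0$, the desired contradiction.

This completes the proof of Proposition 4.1, and hence of Theorem 1.1. ∎
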